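\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{claim}{Claim}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CK}{{\mathcal L}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\qedsymbol}{$\diamondsuit$}

\begin{document}
\title[Critical dimensions for the constraints system]
{The critical dimensions for the stability of the Einstein-Lichnerowicz constraints system}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the conformal constraints system of general relativity with a positive cosmological constant and a massless scalar field. In the focusing case, on arbitrary closed manifolds and with no near-CMC assumption, we prove that it is stable with respect to the data if and only if the dimension is at most $21$. For vacuum data with constant mean curvature, the critical dimension is $29$.
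\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n\ge3$ and let $\Lambda>0$. Consider the Einstein equations with cosmological constant $\Lambda$, coupled to a massless scalar field. An initial data set for them consists of a Riemannian metric $\hat g$ on $M$, a symmetric $2$-tensor $\hat K$ and two functions $\psi,\psi_1$ such that
\begin{equation}\label{constraints}
\left\{\begin{aligned}
&R_{\hat g}+(\tr_{\hat g}\hat K)^2-|\hat K|_{\hat g}^2=\psi_1^2+|d\psi|^2_{\hat g}+2\Lambda,\\
&\dv_{\hat g}\hat K-d\tr_{\hat g}\hat K=\psi_1\,d\psi .
\end{aligned}\right.
\end{equation}
Every such set has a maximal globally hyperbolic development \cite{ChoGe}. Let
$$N=\frac{2n}{n-2},\qquad c_n=\frac{n-2}{4(n-1)},\qquad \kappa=\frac{n-1}{n}.$$
In the conformal method, see \cite{CIP}, one chooses smooth data $F=(g,\tau,\psi,\pi,\sigma)$, where $g$ is a metric, $\tau,\psi,\pi$ are functions and $\sigma$ is a traceless and divergence-free symmetric $2$-tensor. One then looks for a solution of \eqref{constraints} of the form
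$$\hat g=u^{N-2}g,\qquad \hat K=\frac{\tau}{n}\hat g+u^{-2}A,\qquad \psi_1=u^{-N}\pi,\qquad A=\sigma+\CK_gW .$$
Here $\CK_gW_{ij}=\nabla_iW_j+\nabla_jW_i-\frac2n(\dv_gW)g_{ij}$. With $\Delta_g=-\dv_g\nabla$, the equations for the positive function $u$ and the vector field $W$ are
\begin{equation}\label{CF}\tag{$C_F$}
\left\{\begin{aligned}
&\Delta_gu+c_n\big(R_g-|d\psi|_g^2\big)u=f(\tau)u^{N-1}+c_n\frac{|A|_g^2+\pi^2}{u^{N+1}},\\
&\dv_gA=\kappa u^Nd\tau+\pi\,d\psi,
\end{aligned}\right.
\end{equation}
where $f(\tau)=c_n(2\Lambda-\kappa\tau^2)$. We always take $W$ orthogonal in $L^2$ to the conformal Killing fields. The data are \emph{focusing} if $f(\tau)>0$ on $M$. In that case a solution can only exist if $M$ carries a metric of positive scalar curvature. We write $F_\alpha\to F_0$ if $g_\alpha,\tau_\alpha,\psi_\alpha$ converge in $C^\infty$ and $\pi_\alpha,\sigma_\alpha$ converge in $C^0$. The stability problem asks whether solutions for the data $F_\alpha$ must then converge, along a subsequence, to a solution for $F_0$.

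\medskip Earlier work on this problem allows a general potential $V(\psi)$ in place of $\Lambda$, and it singles out the dimension $6$. Druet and Hebey \cite{DruHeb} proved that the scalar equation is stable for $n\le5$ and that this fails for $n=6$. Druet and Premoselli \cite{DruPre} proved the stability of the coupled system on the round $3$-sphere when $\pi\not\equiv0$. Premoselli \cite{Pre} extended this to locally conformally flat manifolds, assuming for $n\ge6$ that $\tau$ and $\psi$ have no common critical point. He also showed that some assumption is needed for $n\ge 6$ if the coefficients of the system are treated as independent. Premoselli and Wei \cite{PreWei} constructed noncompact sets of solutions for $n\ge6$ with suitable potentials.

We show that for the equations \eqref{constraints} the critical dimension is much larger. Neither conformal flatness nor a condition on critical points is needed.

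\begin{thm}\label{Th1}
\emph{(i)} Let $3\le n\le21$. Let $F_0$ be focusing data with $\pi_0\not\equiv0$, and let $F_\alpha\to F_0$. Assume that $g_\alpha=g_0$ for all $\alpha$, or that $g_0$ has no nonzero conformal Killing field. Then every sequence $(u_\alpha,W_\alpha)$ of solutions of \eqref{CF} with $F=F_\alpha$ has a subsequence which converges in $C^{1,\theta}$, for all $0<\theta<1$, to a solution of \eqref{CF} with $F=F_0$.

\emph{(ii)} Let $n\ge22$ and let $M$ carry a metric of positive scalar curvature. Then there are data $F_\alpha\to F_0$ as in \emph{(i)}, with $g_\alpha=g_0$, and solutions with $\max u_\alpha\to+\infty$. If $n\ge23$, one can take $F_\alpha=F_0$ for all $\alpha$.
\end{thm}

The condition on critical points in \cite{Pre} never holds in vacuum, where $\psi=\pi=0$. For vacuum data with constant mean curvature $\tau$, the classical setting of the conformal method, we find a second critical dimension.

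\begin{thm}\label{Th2}
Consider focusing data with $\psi=\pi=0$, with $\tau$ constant and with $\sigma\not\equiv0$.

\emph{(i)} If $3\le n\le29$, the conclusion of Theorem \ref{Th1}\emph{(i)} holds for every convergent sequence $F_\alpha\to F_0$ of such data.

\emph{(ii)} If $n\ge30$ and $M$ carries a metric of positive scalar curvature, there are such data for which \eqref{CF} has a sequence of solutions with $\max u_\alpha\to+\infty$.
\end{thm}

If $\sigma\equiv0$, the equation in Theorem \ref{Th2} is the Yamabe equation. Its critical dimension is $24$, by the work of Khuri-Marques-Schoen \cite{KMS}, Brendle \cite{Bre} and Brendle-Marques \cite{BreMa}. Thus any nonzero $\sigma$ restores compactness in dimensions $25$ to $29$. The positive mass theorem plays no role in our proofs.

For vacuum data with nonconstant $\tau$ and $\sigma_0\not\equiv0$, we obtain the conclusion of Theorem \ref{Th1}(i) for $n\le21$ provided that the volumes are bounded, or that the $u_\alpha$ are bounded from below. We do not decide this case when $22\le n\le29$.

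\medskip The main new point in the proof is the use of general covariance. A concentrating solution is close to a slice of de Sitter space. We show that the variation of $\tau$ across this slice is, to the relevant order, either excluded by the momentum constraint or produced by moving the slice inside de Sitter space. We therefore compare the solution with an exact, non-umbilic slice. The Poho\v{z}aev identity is replaced by the conservation law of a Killing field of de Sitter space, in the spirit of Moncrief's work on linearization stability \cite{Mon}. What remains is a quadratic form in the Taylor coefficients of $g$ and $\psi$ of degree at most $\frac{n-2}{4}$, and its sign gives the numbers $21$ and $29$. For the metric, this form is the one introduced in \cite{Bre,KMS}, where degrees up to $\frac{n-2}2$ matter. The organization of the blow-up analysis follows \cite{DruHeb,DruPre}, and goes back to Schoen, Li-Zhu \cite{LiZhu} and Druet \cite{Dru}. The examples adapt the constructions of \cite{Bre,BreMa,PreWei}.

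\medskip Section \ref{secPDE} states the a priori estimate behind both stability results. It is proved in section \ref{secproof}, assuming the local analysis carried out in section \ref{seclocal}. Section \ref{secexamples} contains the examples. Sections \ref{secHarnack} to \ref{secform} prove the auxiliary results.

\section{A PDE result}\label{secPDE}

Let $F_\alpha\to F_0$ with $F_0$ focusing, and let $(u_\alpha,W_\alpha)$ be corresponding solutions. We make one of the following two assumptions.

\smallskip\noindent{\bf (H1)} $n\le21$, and either $g_\alpha=g_0$ for all $\alpha$ or $g_0$ has no nonzero conformal Killing field.

\smallskip\noindent{\bf (H2)} $n\le29$, $\psi_\alpha=\pi_\alpha=0$ and $\tau_\alpha$ is constant.

\smallskip\noindent Under (H1), the operators $\dv_{g_\alpha}\CK_{g_\alpha}$ have uniformly bounded inverses on the orthogonal complements of their kernels. Under (H2), we have $W_\alpha=0$.

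\begin{thm}\label{Th3}
Assume \emph{(H1)} or \emph{(H2)}, and assume that
\begin{equation}\label{lower}
u_\alpha\ge\eps_0\quad\hbox{on }M
\end{equation}
for some $\eps_0>0$. Then $(u_\alpha)$ is bounded in $L^\infty(M)$.
\end{thm}

By elliptic theory, $u_\alpha$ and $W_\alpha$ are then bounded in $W^{2,q}$ for all $q<\infty$. Claim \ref{claimlower} below shows that \eqref{lower} holds in all the situations described in the introduction. Hence Theorem \ref{Th3} implies Theorems \ref{Th1}(i) and \ref{Th2}(i). Taking $\sigma_\alpha=0$, it also shows that $\inf_\alpha\min u_\alpha=0$ for any unbounded sequence of solutions of the Yamabe equation in dimension $n\le29$.

\section{Notations}\label{secnot}

We denote by $\xi$ the Euclidean metric, by $B_r$ the ball of radius $r$ centered at $0$ in $\RR^n$, and by $\omega$ the volume of ${\mathbb S}^{n-1}$. The notation $a\lesssim b$ means $a\le Cb$ with $C$ independent of $\alpha$, and $a\approx b$ means $a\lesssim b\lesssim a$. We pass to subsequences freely. We set
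$$m=\frac{n-2}2,\qquad d=\Big\lfloor\frac m2\Big\rfloor,\qquad \jy=(1+|y|^2)^{\frac12},$$
and, for $t>0$ and $z\in\RR^n$,
$$U=\jy^{2-n},\qquad U_{t,z}(y)=t^{-m}U\Big(\frac{y-z}t\Big),\qquad Z=y\cdot\nabla U+mU=m\frac{1-|y|^2}{1+|y|^2}\,U .$$
The $U_{t,z}$ are the only positive solutions of $\Delta_\xi v=n(n-2)v^{N-1}$ in $\RR^n$, see \cite{CGS}. Let $L_{t,z}=\Delta_\xi-n(n+2)U_{t,z}^{N-2}$ and $L=L_{1,0}$. A solution of $Lw=0$ which tends to $0$ at infinity, or which belongs to $\dot H^1(\RR^n)$, is a linear combination of $Z$ and the $\partial_iU$, see \cite{BiEg,ChenLin}. In particular it vanishes if $w(0)=0$ and $\nabla w(0)=0$.

\medskip Let $H$ be a polynomial with values in traceless symmetric matrices and let $\Psi$ be a real polynomial, both of degree at most $d$. For $\gamma=\exp(\eps H)$ we have
$$\Delta_\gamma+c_n\big(R_\gamma-\eps^2|d\Psi|^2_\gamma\big)=\Delta_\xi+\eps P_1+\eps^2P_2+O(\eps^3),$$
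where, by the expansion of the scalar curvature in \cite{Bre},
\begin{equation}\label{P12}
\begin{aligned}
P_1w&=\partial_i(H_{ij}\partial_jw)+c_n(\partial_i\partial_jH_{ij})w,\\
P_2w&=-\tfrac12\partial_i(H_{ik}H_{kj}\partial_jw)\\
&\quad+c_n\Big(-\partial_i(H_{ij}\partial_kH_{kj})+\tfrac12|\dv H|^2-\tfrac14|\nabla H|^2-|\nabla\Psi|^2\Big)w .
\end{aligned}
\end{equation}
Write $V=U_{t,z}$. The tensor $c_n\nabla^2(V^2)-dV\otimes dV$ is a multiple of $\xi$, so $\int VP_1V=0$. Differentiating in $(t,z)$, we see that $P_1V$ is orthogonal to the kernel of $L_{t,z}$. Since $P_1V=O(\jy^{d-n})$ belongs to $L^{2n/(n+2)}$, the equation
\begin{equation}\label{corrector}
L_{t,z}\phi=-P_1V
\end{equation}
has solutions $\phi\in\dot H^1$. We define, independently of the choice of $\phi$,
\begin{equation}\label{defB}
{\mathcal B}(t,z)=-\int_{\RR^n}\big(VP_2V+\phi P_1V\big),\qquad {\mathcal Q}(H,\Psi)=\partial_t{\mathcal B}(1,0).
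\end{equation}
We have $-{\mathcal B}=\int(VP_2V+2\phi P_1V+\phi L_{t,z}\phi)$, and this expression is stationary in $\phi$. Hence, if $\partial$ is a derivative in $(t,z)$ and $\phi\in\dot H^1$ is any solution of \eqref{corrector},
\begin{equation}\label{derB}
-\frac12\partial{\mathcal B}=\int_{\RR^n}\Big(\partial V\,P_2V+\phi\,P_1\partial V-\frac{2n(n+2)}{n-2}V^{N-3}\phi^2\,\partial V\Big).
\end{equation}
Note that $\partial_tV=-Z$ at $(t,z)=(1,0)$. The sign of ${\mathcal Q}$ is determined in Proposition \ref{propform}.

\section{Proof of Theorem \ref{Th3}}\label{secproof}

Distances $d_\alpha$ and balls $B_x(s)$ in $M$ refer to $g_\alpha$. Fix $C_0>\sup_\alpha\|c_nR_{g_\alpha}\|_\infty$ and let $G_\alpha$ be the Green function of $\Delta_{g_\alpha}+C_0$. Then $G_\alpha\approx d_\alpha^{2-n}$, and $(n-2)\omega\, d_\alpha^{n-2}G_\alpha\to1$ as $d_\alpha\to0$, uniformly in $\alpha$. The first equation of \eqref{CF} gives
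\begin{equation}\label{green}
u_\alpha(x)\ge\int_MG_\alpha(x,\cdot)\Big(f(\tau_\alpha)u_\alpha^{N-1}+c_n\frac{|A_\alpha|^2+\pi_\alpha^2}{u_\alpha^{N+1}}\Big).
\end{equation}
Since $u_\alpha$ is the Green potential of a positive function, we also get, for all $x$ and all small $s$,
\begin{equation}\label{weakH}
s^{-n}\int_{B_x(s)}u_\alpha+s^{2-n}\int_{B_x(s)}\Big(u_\alpha^{N-1}+\frac{|A_\alpha|^2}{u_\alpha^{N+1}}\Big)\lesssim\inf_{B_x(s)}u_\alpha .
\end{equation}
We shall use the elementary inequality
\begin{equation}\label{elem}
a^{q_0}\le u^{N-1}+a^2u^{-N-1}\quad\hbox{for }a\ge0,\ u>0,\qquad q_0=1-\frac1N .
\end{equation}

\begin{claim}\label{claimlower}
The bound \eqref{lower} holds if $\pi_0\not\equiv0$. It also holds if $\sigma_0\not\equiv0$ and $\int_Mu_\alpha^N|d\tau_\alpha|$ is bounded.
\end{claim}

\begin{proof}
By \eqref{green} and \eqref{elem}, $\min u_\alpha\gtrsim\int(|A_\alpha|+|\pi_\alpha|)^{q_0}$. This settles the first case. In the second one, $\dv\CK_{g_\alpha}W_\alpha$ is bounded in $L^1$, so $A_\alpha$ is bounded in $L^q$ for $1<q<\frac n{n-1}$. Since $\int\langle A_\alpha,\sigma_\alpha\rangle=\int|\sigma_\alpha|^2$, the $L^1$-norm of $A_\alpha$ is bounded from below. By H\"older's inequality, so is $\int|A_\alpha|^{q_0}$.
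\end{proof}

We now assume \eqref{lower} and set
$$\Phi_\alpha=u_\alpha^N+|A_\alpha|,\qquad \ell_\alpha=\big(\max_M\Phi_\alpha\big)^{-\frac1n},\qquad s_\alpha=\ell_\alpha^{\frac14}.$$
We suppose, for a contradiction, that $\ell_\alpha\to0$. The second equation of \eqref{CF} gives $\|W_\alpha\|_{C^1}\lesssim s_\alpha^{-4n}$. Apply Proposition \ref{propKorn} with $J=4n+1$ to $s^{-1}W_\alpha(s\,\cdot)$ in normal coordinates. We obtain, for all $x\in M$ and $0<s\le s_\alpha$,
\begin{equation}\label{reg}
\sup_{B_x(s/2)}|A_\alpha|\lesssim\Big(s^{-n}\int_{B_x(s)}|A_\alpha|^2\Big)^{\frac12}+s\sup_{B_x(s)}u_\alpha^N|d\tau_\alpha|+1 .
\end{equation}
All the analysis takes place below the scale $s_\alpha$. A first consequence of \eqref{reg} is the Harnack inequality of Proposition \ref{propHarnack}.

\begin{claim}\label{claimLiouville}
Let $x_\alpha\in M$ and $\nu_\alpha=o(s_\alpha)$. Assume that $\nu_\alpha^n\Phi_\alpha(x_\alpha)\gtrsim1$ and that $\nu_\alpha^n\Phi_\alpha$ is bounded on $B_{x_\alpha}(r\nu_\alpha)$ for each $r>0$. Then, in normal coordinates at $x_\alpha$, $\nu_\alpha^nA_\alpha(\nu_\alpha\cdot)\to0$ locally uniformly, and $\nu_\alpha^mu_\alpha(\nu_\alpha\cdot)$ converges in $C^1_{loc}(\RR^n)$ to a positive multiple of some $U_{t,z}$.
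\end{claim}

\begin{proof}
Let $u$ and $A$ be the rescaled quantities. By Proposition \ref{propHarnack}, $u$ is locally bounded from below and its Laplacian is locally bounded. So $u$ converges in $C^1_{loc}$ to a positive function. Fix $r_0>0$ and let $a(r)=\sup_{B_r}|A|$. For $r_0\le r<r'\le2r_0$, \eqref{reg} gives
$$a(r)\le C(r'-r)^{-\frac n2}a(r')^{1-\frac{q_0}2}\Big(\int_{B_{2r_0}}|A|^{q_0}\Big)^{\frac12}+o(1),$$
with $C$ independent of $r_0$. By Young's inequality and the iteration lemma \cite[Lemma 4.3]{HanLin},
$$a(r_0)^{q_0}\le Cr_0^{-n}\int_{B_{2r_0}}|A|^{q_0}+o(1)\le Cr_0^{-2}u(0)+o(1),$$
where we used \eqref{weakH} and \eqref{elem}. Since $r_0$ is arbitrary, $A\to0$ locally uniformly. The limit of $u$ then solves $\Delta_\xi v=cv^{N-1}$ with $c=\lim f(\tau_\alpha(x_\alpha))>0$, and we conclude with \cite{CGS}.
\end{proof}

\begin{claim}\label{claimpoints}
There are nonempty finite sets ${\mathcal X}_\alpha$ of critical points of $u_\alpha$ such that $d_\alpha(x,x')^mu_\alpha(x)\ge1$ for distinct $x,x'\in{\mathcal X}_\alpha$, and
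\begin{equation}\label{weakest}
\min\big(d_\alpha(\cdot,{\mathcal X}_\alpha),s_\alpha\big)^n\,\Phi_\alpha\lesssim1\quad\hbox{on }M .
\end{equation}
\end{claim}

\begin{proof}
Let ${\mathcal C}_\alpha$ be the compact set of critical points at which $s_\alpha^mu_\alpha\ge1$. We choose points successively. At each step we maximize $u_\alpha$ among the $x\in{\mathcal C}_\alpha$ such that $d_\alpha(x,x')^mu_\alpha(x)\ge1$ for all the points $x'$ already chosen. The process stops. The resulting set ${\mathcal X}_\alpha$ has the separation property, and
\begin{equation}\label{maximal}
d_\alpha(\cdot,{\mathcal X}_\alpha)^mu_\alpha<1\quad\hbox{on }{\mathcal C}_\alpha .
\end{equation}
Suppose that the maximum of the left-hand side of \eqref{weakest}, attained at $x_\alpha$, tends to infinity. Then Claim \ref{claimLiouville} applies with $\nu_\alpha=\Phi_\alpha(x_\alpha)^{-1/n}$. The limit has a strict maximum, so $u_\alpha$ has a critical point at distance $O(\nu_\alpha)$ from $x_\alpha$ at which $u_\alpha\approx\nu_\alpha^{-m}$. This point violates \eqref{maximal}. Finally, \eqref{weakest} shows that ${\mathcal X}_\alpha\neq\emptyset$, since $\ell_\alpha=o(s_\alpha)$.
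\end{proof}

Let $16\rho_\alpha$ be the minimum of $s_\alpha$ and of the distances between distinct points of ${\mathcal X}_\alpha$. We say that $x_\alpha\in{\mathcal X}_\alpha$ is a \emph{concentration sequence} if
$$\rho_\alpha^n\sup_{B_{x_\alpha}(8\rho_\alpha)}\Phi_\alpha\to+\infty .$$
In this case, denote the supremum by $\nu_\alpha^{-n}$. By \eqref{weakest} it is attained at distance $O(\nu_\alpha)$ from $x_\alpha$, and Claim \ref{claimLiouville} applies there. Since $x_\alpha$ is a critical point, the limit profile is centered at $x_\alpha$. We define $\mu_\alpha\approx\nu_\alpha$ by
$$u_\alpha(x_\alpha)=\Big(\frac{n(n-2)}{f(\tau_\alpha(x_\alpha))}\Big)^{\frac m2}\mu_\alpha^{-m},\qquad\hbox{and we let}\quad \widetilde U_\alpha=u_\alpha(x_\alpha)\Big(1+\frac{d_\alpha(x_\alpha,\cdot)^2}{\mu_\alpha^2}\Big)^{-m}.$$
Then $u_\alpha/\widetilde U_\alpha\to1$ uniformly on $B_{x_\alpha}(r\mu_\alpha)$ for each $r$. Since $\int nU^{N-1}=\omega$, it follows that
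\begin{equation}\label{greenbubble}
\int_{B_{x_\alpha}(\rho_\alpha)}G_\alpha(y_\alpha,\cdot)f(\tau_\alpha)u_\alpha^{N-1}\ge\big(1-o(1)\big)\widetilde U_\alpha(y_\alpha)
\end{equation}
whenever $d_\alpha(x_\alpha,y_\alpha)\to0$ and $d_\alpha(x_\alpha,y_\alpha)/\mu_\alpha\to+\infty$.

\begin{claim}\label{claimlocal}
For any concentration sequence, $\rho_\alpha=O(\sqrt{\mu_\alpha})$, and $u_\alpha/\widetilde U_\alpha\to1$ uniformly on $B_{x_\alpha}(\rho_\alpha/2)$.
\end{claim}

This claim is proved in section \ref{seclocal}. Let us deduce the theorem from it.

If $\rho_\alpha\gtrsim s_\alpha$, then by \eqref{weakest} the point of ${\mathcal X}_\alpha$ nearest to a maximum point of $\Phi_\alpha$ forms a concentration sequence with $\mu_\alpha\approx\ell_\alpha$. Claim \ref{claimlocal} gives $\rho_\alpha=O(s_\alpha^2)$, which is absurd. Hence $\rho_\alpha=o(s_\alpha)$, and $16\rho_\alpha$ is the distance between two points $x_{1,\alpha}$ and $x_{2,\alpha}$ of ${\mathcal X}_\alpha$.

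Suppose that some concentration sequence $x_\alpha$ lies at distance $O(\rho_\alpha)$ from $x_{1,\alpha}$. Then there is another point $x_\alpha'\in{\mathcal X}_\alpha$ at distance $O(\rho_\alpha)$ from $x_\alpha$. We can arrange that
\begin{equation}\label{second}
\int_{B_{x'_\alpha}(\rho_\alpha)}u_\alpha^{N-1}\gtrsim\mu_\alpha^m .
\end{equation}
Indeed, if $x'_\alpha$ is also a concentration sequence, we exchange the two points if necessary so that $\mu_\alpha\le\mu_\alpha'$. Otherwise, Claim \ref{claimpoints} and Proposition \ref{propHarnack} give $u_\alpha\gtrsim\rho_\alpha^{-m}$ on $B_{x_\alpha'}(\rho_\alpha)$. Now \eqref{green}, \eqref{greenbubble} and \eqref{second} give $u_\alpha\ge(1+c)\widetilde U_\alpha$ on $\partial B_{x_\alpha}(\rho_\alpha/4)$ for some $c>0$. This contradicts Claim \ref{claimlocal}.

So there is no such sequence. By \eqref{weakest}, $\rho_\alpha^n\Phi_\alpha$ is then bounded on $B_{x_{1,\alpha}}(r\rho_\alpha)$ for each $r$, and Claim \ref{claimLiouville} applies with $\nu_\alpha=\rho_\alpha$. The points $x_{1,\alpha}$ and $x_{2,\alpha}$ give two distinct critical points of some $U_{t,z}$. This is impossible, and Theorem \ref{Th3} is proved.

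\section{Local blow up analysis - Proof of Claim \ref{claimlocal}}\label{seclocal}

We drop the index $\alpha$. We multiply the physical metric $\hat g$ by a constant so that $f(\tau(x_\alpha))=n(n-2)$. This multiplies $u,W,\sigma,\pi,\tau$ and $\Lambda$ by constants which converge to positive limits.

\subsection*{Rescaling} The two equations of \eqref{CF}, regarded as equations for $(u,A)$, are invariant under
$$(g,u,A,\pi)\mapsto(\Omega^{N-2}g,\Omega^{-1}u,\Omega^{-2}A,\Omega^{-N}\pi).$$
By \cite{LeePa} there is a factor $\Omega=1+O(|x|^2)$ such that, in normal coordinates for $\Omega^{N-2}g$ at $x_\alpha$, the determinant of this metric is $1+O(|x|^7)$. We keep these coordinates and modify $\Omega$ by $O(|x|^7)$ so that the determinant is exactly $1$. The charts and the factors are uniformly bounded in $C^\infty$. In the variable $y=x/\mu$ we set
$$\gamma=e^{h}=(\Omega^{N-2}g)(\mu y),\qquad v=\mu^m(\Omega^{-1}u)(\mu y).$$
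From now on $\tau$ and $\psi$ stand for $\tau(\mu y)$ and $\psi(\mu y)-\psi(0)$, and $\pi=O(\mu^n)$ is the rescaled momentum. We write $A$ for the traceless symmetric matrix which represents $\mu^n(\Omega^{-2}A)(\mu y)$ in the $\gamma$-orthonormal frame $e^{-h/2}$. For a quadruple ${\bf z}=(h,v,A,\tau)$ let
$${\mathcal H}({\bf z})=\Delta_\gamma v+c_nR_\gamma v-f(\tau)v^{N-1}-c_n\frac{|A|^2}{v^{N+1}},\qquad{\mathcal M}({\bf z})=\dv_\gamma A-\kappa v^Nd\tau .$$
The system becomes
\begin{equation}\label{resc}
{\mathcal H}({\bf z})=c_n|d\psi|_\gamma^2v+c_n\pi^2v^{-N-1},\qquad{\mathcal M}({\bf z})=\pi\,d\psi .
\end{equation}
We know that $v\to U$ in $C^1_{loc}$, that $A\to0$ in $C^0_{loc}$, and that $v(0)=1$, $\nabla v(0)=0$. Let
$$R=\sup\Big\{r\le\frac\rho\mu\ :\ |v-U|\le\frac12U\hbox{ on }B_r\Big\},\qquad\delta=R^{2-n},\qquad\varpi=\mu\jy .$$
Then $R\to+\infty$. By \eqref{weakest} and Proposition \ref{propHarnack}, applied on annuli,
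\begin{equation}\label{crude}
v\approx U,\qquad|A|\lesssim\jy^{1-2n},\qquad|\Delta_\gamma v|\lesssim\jy^{-n}\qquad\hbox{on }B_{4R}.
\end{equation}
With \eqref{green} and \eqref{greenbubble}, this gives
\begin{equation}\label{beta}
\delta^{-1}v(Rx)\to|x|^{2-n}+\beta(x)\ \hbox{ in }C^1_{loc}(B_4\setminus\{0\}),\qquad\beta\ge0 .
\end{equation}
By \eqref{lower} we have $v\gtrsim\mu^m$, and therefore
\begin{equation}\label{Rmu}
\mu R^2\lesssim1 .
\end{equation}
So $\varpi\lesssim R^{-2}\jy$. Since $d+1>\frac m2$, we obtain the basic estimate
\begin{equation}\label{basic}
\varpi^{d+1}=o(\sqrt\delta)\,\jy^{\frac m2}\quad\hbox{uniformly on }B_{4R}.
\end{equation}
Under (H1) we have $d\le4$, so that terms of order $\varpi^5$ are covered by \eqref{basic}.

\subsection*{A slice of de Sitter space} For $a\in\RR^n$ and $b\in\RR$ let
\begin{align*}
T_*&=\big(n+2-(n-2)|y|^2\big)\,a\cdot y+b\big(2(n+2)-(n-4)|y|^2\big)|y|^2,\\
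W_*&=-\frac{U^2}{2(n-2)}\,(a+2by).
\end{align*}
A direct computation gives
\begin{equation}\label{linmom}
\dv_\xi\CK_\xi W_*=\kappa U^NdT_* .
\end{equation}
Every polynomial $T$ can be written uniquely as $\sum|y|^{2i}T_{i,l}$, with $T_{i,l}$ harmonic and homogeneous of degree $l$. Let $H$, $\Psi$ and $T$ be the Taylor polynomials of degree $d$ at $0$ of $h$, $\psi$ and $\tau-\tau(0)-T_*$. We choose $a=O(\mu^3)$ and $b=O(\mu^4)$ so that
\begin{equation}\label{gauge}
T_{1,1}=0,\qquad T_{2,0}=0 .
\end{equation}
Here we take $a=0$ if $d<3$ and $b=0$ if $d<4$. Under (H2) we have $a=0$, $b=0$ and $T=0$. By the choice of coordinates, $H$ is traceless, $H=O(|y|^2)$ and $H(y)y=0$.

Let $g_S=4\jy^{-4}\xi$ be the round metric and let $\eta_0=\arctan\frac{\tau(0)}{2n}$. Since $2\Lambda=4n(n-1)+\kappa\tau(0)^2$, the metric
$$\frac{\cos^2\eta_0}{4\cos^2\eta}\big(g_S-d\eta^2\big)$$
is the de Sitter metric with cosmological constant $\Lambda$. It has the Killing field
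\begin{equation}\label{Killing}
\zeta\cos\eta\,\partial_\eta+\sin\eta\,\nabla^{g_S}\zeta,\qquad\zeta=\frac{1-|y|^2}{1+|y|^2}.
\end{equation}
Consider over $B_{4R}$ the graph $\eta=\eta_0+\varphi$, where $\varphi=|y|^2(a\cdot y+b|y|^2)\jy^{-2}$. Its metric and its shape operator are
$$\frac{\cos^2\eta_0}{4\cos^2\eta}\big(g_S-d\varphi^2\big),\qquad\frac{2\cos\eta}{\cos\eta_0}\,\frac{(g_S-d\varphi^2)^{-1}\nabla_{g_S}^2\varphi+\tan\eta\,{\rm Id}}{(1-|d\varphi|_{g_S}^2)^{1/2}} .$$
We write the metric as $v_*^{N-2}e^{h_*}$ with $h_*$ traceless. This defines a quadruple ${\bf z}_*=(h_*,v_*,A_*,\tau_*)$ which satisfies exactly
$${\mathcal H}({\bf z}_*)=0,\qquad{\mathcal M}({\bf z}_*)=0 .$$
We have $|\nabla^k\varphi|\lesssim\varpi^3\jy^{-2-k}$ for all $k$. At first order in $\varphi$, the mean curvature changes by $2(n\varphi-\Delta_{g_S}\varphi)=T_*$, and $A_*$ is the traceless part of $\frac12\jy^{2-2n}\nabla^2(\jy^2\varphi)$, which equals $\CK_\xi W_*$. Hence
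\begin{equation}\label{slice}
\begin{aligned}
h_*&=O(\varpi^6),&v_*&=U\big(1+O(\varpi^3)\big),\\
\tau_*&=\tau(0)+T_*+O(\varpi^6),\qquad&A_*&=\CK_\xi W_*+O(\varpi^6U^N)=O(\varpi^3U^N).
\end{aligned}
\end{equation}
Moreover $v_*(0)=1$ and $\nabla v_*(0)=0$. Under (H2), all the error terms in \eqref{slice} vanish.

The lapse and the shift of a Killing field along a slice of a vacuum space-time lie in the kernel of the formal adjoint of the linearized constraint map \cite{Mon}. In our variables, \eqref{Killing} thus gives a function $Z_*$ and a vector field $X_*$ such that
\begin{equation}\label{KID}
\int\Big(Z_*\,D{\mathcal H}({\bf z}_*)\dot{\bf z}+X_*\cdot D{\mathcal M}({\bf z}_*)\dot{\bf z}\Big)dy=0
\end{equation}
for all compactly supported variations $\dot{\bf z}$. Up to constant factors, $Z_*$ is the lapse times $v_*$ and $X_*$ is the shift. We normalize them so that
\begin{equation}\label{ZX}
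Z_*=Z+O(\varpi^3U),\qquad X_*=O(\jy).
\end{equation}
The estimates \eqref{slice} and \eqref{ZX} can be differentiated, each derivative giving a factor $\jy^{-1}$.

\subsection*{Comparison with the slice} Fix a norm on polynomials of degree at most $d$, and let
$$w=v-v_*,\qquad S=A-A_*,$$
$$\Theta=\sqrt\delta+\|H\|+\|\Psi\|+\|T\|+\Big(\int_{B_{4R}}|S|^2U^{-N}\Big)^{\frac12}.$$
By \eqref{crude} and \eqref{slice},
\begin{equation}\label{tail}
|S|^2U^{-N}\lesssim\jy^{2-2n}.
\end{equation}
So $\Theta\to0$ by dominated convergence. By \eqref{basic} and \eqref{slice}, on $B_{4R}$ we have
\begin{equation}\label{defe}
e:=\sum_{k=0}^2\jy^k\big|\nabla^k(h,h_*,\psi,\tau-\tau_*)\big|\lesssim\min\big(\Theta\jy^{\frac m2},\varpi\big).
\end{equation}
Also, $\Theta^{-1}(h,h_*,\psi,\tau-\tau_*)$ converges in $C^2_{loc}$ to $(\bar H,0,\bar\Psi,\bar T)$, where $(\bar H,\bar\Psi,\bar T)$ is the limit of $\Theta^{-1}(H,\Psi,T)$.

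\begin{claim}\label{claimw}
We have $|w|+\jy|\nabla w|\lesssim\Theta\jy^{-m}$ on $B_R$.
\end{claim}

\begin{proof}
We first show that
\begin{equation}\label{source}
\big(|A|^2+|A_*|^2+\pi^2\big)U^{-N-1}\lesssim\Theta\jy^{-m-2}\quad\hbox{on }B_{2R}.
\end{equation}
Under (H2) this follows from \eqref{basic}, since $|A|\lesssim\mu^n\lesssim\varpi^n\jy^{-n}\lesssim\jy^{-2n}$ gives $|A|^2U^{-N-1}\lesssim\varpi^n\jy^{-2}\lesssim\sqrt\delta\,\jy^{-m-2}$. The same computation applies to any term of size $O(\mu^n)$, and in particular to $\pi$. Under (H1), apply \eqref{reg} on a ball centered at $y$ of radius comparable to $\jy$. Since $\jy|\nabla\tau|\lesssim e+\varpi^3$, we get
$$|A|\lesssim\Theta\jy^{-\frac{3n}2}+\varpi^3\jy^{-2n}+\mu^n .$$
Where the first term is the largest, we multiply this bound by the one in \eqref{crude}. Elsewhere we square it. As $U^{-N-1}=\jy^{3n-2}$, this gives \eqref{source} with the help of \eqref{basic}.

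Subtracting the equations for $v$ and $v_*$, and using \eqref{defe} and \eqref{source}, we find
\begin{equation}\label{eqw}
|\Delta_\gamma w-qw|\lesssim\Theta\jy^{-m-2}\quad\hbox{on }B_{2R},\qquad q=f(\tau_*)\frac{v^{N-1}-v_*^{N-1}}{v-v_*}.
\end{equation}
Here $q=O(\jy^{-4})$, and $q\to n(n+2)U^{N-2}$ locally uniformly. For a large fixed $r_0$,
$$(\Delta_\gamma-q)|y|^{-m}\ge\tfrac12m^2|y|^{-m-2}\quad\hbox{on }B_{2R}\setminus B_{r_0}.$$
On $\partial B_{2R}$ we have $|w|\lesssim\delta\le\Theta R^{-m}$. The maximum principle gives
$$\|w\|_*:=\sup_{B_{2R}}\jy^m|w|\lesssim\Theta+\sup_{B_{r_0}}|w| .$$
If $\|w\|_*/\Theta\to+\infty$, then $w/\|w\|_*$ converges in $C^1_{loc}$ to a nonzero element of the kernel of $L$. This limit tends to $0$ at infinity and vanishes at $0$ together with its gradient, which is impossible. So $\|w\|_*\lesssim\Theta$, and the gradient bound follows from \eqref{eqw}.
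\end{proof}

\begin{claim}\label{claimS}
We have $\bar T=0$, and $S/\Theta\to0$ locally uniformly.
\end{claim}

\begin{proof}
Under (H2) this is clear, since $\mu^n=o(\Theta)$. Assume (H1), so that $\mu^5=o(\Theta)$. We work on a fixed ball. Let $\tilde g=g(\mu y)=\xi+O(\mu^2)$ and $\widetilde W=\mu^{n-1}W(\mu y)$. Then
$$\CK_{\tilde g}\widetilde W=\Omega^2e^{h/2}Ae^{h/2}+O(\mu^n),\qquad\dv_{\tilde g}\CK_{\tilde g}\widetilde W=\kappa(\Omega v)^Nd\tau+O(\mu^n).$$
Here $\Omega-1$ and $h$ are $O(\mu^2)$, while $W_*$ and $T_*$ are $O(\mu^3)$. By \eqref{linmom}, \eqref{slice} and Claim \ref{claimw}, the field $W'=\Theta^{-1}(\widetilde W-W_*)$ satisfies
$$\CK_{\tilde g}W'=\big(1+o(1)\big)\frac S\Theta+o(1),\qquad\dv_{\tilde g}\CK_{\tilde g}W'=\kappa U^Nd\bar T+o(1).$$
In particular $\CK_{\tilde g}W'$ is bounded in $L^2$. Since $\mu\le s_\alpha$, we also have $\mu^{4n+1}\|W'\|_{H^1}\to0$. By Proposition \ref{propKorn}, $S/\Theta$ converges locally uniformly to a tensor $\bar S$. Moreover, on each ball, $\bar S$ is the sum of a tensor $\CK_\xi\bar W$ with $\bar W\in H^1$ and of a polynomial, whose degree is bounded independently of the ball. We have $\int|\bar S|^2U^{-N}\le1$ and $\dv_\xi\bar S=\kappa U^Nd\bar T$, and $\bar T$ satisfies \eqref{gauge}. Proposition \ref{proprigid} gives $\bar T=0$ and $\bar S=0$.
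\end{proof}

By these two claims, $w/\Theta$ converges in $C^1_{loc}$ to a solution $\phi=O(\jy^{-m})$ of $L\phi=-P_1U$. Here and below, $P_1$ and $P_2$ are associated with $(\bar H,\bar\Psi)$. Since $\Delta_\xi\phi\in L^{2n/(n+2)}$ and $\phi$ tends to $0$ at infinity, we have $\phi\in\dot H^1$.

\begin{claim}\label{claimbeta}
We have $\Theta\lesssim\sqrt\delta$, and $\beta=0$ on $\overline{B_1}\setminus\{0\}$.
\end{claim}

\begin{proof}
Let $\chi_0$ be smooth and nonincreasing, equal to $1$ near $0$ and supported in $[0,1)$. Let $\chi=\chi_0(|y|/R)$ and
$${\mathcal I}({\bf z})=\int\chi\big(Z_*{\mathcal H}({\bf z})+X_*\cdot{\mathcal M}({\bf z})\big)dy .$$
We compute ${\mathcal I}({\bf z})$ in two ways. First, in \eqref{resc} the terms containing $\pi$ contribute $O(\mu^{2n}R^{3n}+\mu^nR^n)=O(R^{-n})$. Therefore
\begin{equation}\label{I1}
{\mathcal I}({\bf z})=c_n\Theta^2\int|\nabla\bar\Psi|^2UZ+o(\Theta^2).
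\end{equation}

Second, we expand ${\mathcal I}$ around ${\bf z}_*$, where it vanishes. By \eqref{KID}, after integration by parts the linear term only involves the annulus where $\nabla\chi\neq0$. On this annulus, $h-h_*$ contributes $O(\delta\sup e)=o(\delta)$, $S$ contributes $O(R^{1-n})$ by \eqref{tail}, and $\tau-\tau_*$ contributes $O(R^{-n})$. What remains is
$$\int w\big(Z\Delta_\xi\chi-2\nabla\chi\cdot\nabla Z\big)+o(\delta).$$
Let $\bar\beta(r)$ be the mean of $\beta$ on $\partial B_r$. By \eqref{beta}, and since $\delta^{-1}Z(Rx)\to-m|x|^{2-n}$,
\begin{equation}\label{I2}
D{\mathcal I}({\bf z}_*)({\bf z}-{\bf z}_*)=\big(\Gamma+o(1)\big)\delta,\qquad\Gamma=m\omega\int_0^1|\chi_0'|\,r^{3-n}\big(r^{n-2}\bar\beta\big)'dr .
\end{equation}
To estimate the remainder, we integrate by parts once in the terms $\Delta_\gamma v$ and $\dv_\gamma A$. Let $e'=(|w|+\jy|\nabla w|)/U$, so that $e'\lesssim\Theta\jy^m$. Since $v\approx v_*\approx U$ and $|A_*|\lesssim U^N$, Taylor's formula gives
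\begin{equation}\label{I3}
{\mathcal I}({\bf z})-D{\mathcal I}({\bf z}_*)({\bf z}-{\bf z}_*)=-c_n\int\chi Z_*\frac{|S|^2}{v^{N+1}}+\int_{B_R}(r_1+r_2).
\end{equation}
Here $r_1$ collects the terms which are linear in $S$, and $r_2$ those which do not contain $S$. They satisfy
\begin{align*}
|r_1|&\lesssim|S|(e+e')\lesssim\Theta\,|S|U^{-\frac N2}\jy^{m-n},\\
|r_2|&\lesssim\jy^{-2}U^2e(e+e')+U^N(e+e')^2\lesssim\Theta^2\big(\jy^{-n-\frac m2}+\jy^{-n-2}\big).
\end{align*}
As $\jy^{m-n}\in L^2(\RR^n)$, Claim \ref{claimS} gives $\int|r_1|=o(\Theta^2)$. Dominated convergence applies to $r_2/\Theta^2$. The terms with a factor $A_*$, $d\tau_*$ or $\tau-\tau_*$ disappear in the limit. Using \eqref{derB}, we obtain
\begin{align*}
\lim\frac1{\Theta^2}\int_{B_R}r_2-c_n\int|\nabla\bar\Psi|^2UZ&=\int\Big(ZP_2U+\phi P_1Z-\frac{2n(n+2)}{n-2}U^{N-3}\phi^2Z\Big)\\
&=\frac12{\mathcal Q}(\bar H,\bar\Psi).
\end{align*}
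Finally, $-Z_*\gtrsim U$ outside $B_2$, and $S=o(\Theta)$ on $B_2$. Combining \eqref{I1}, \eqref{I2} and \eqref{I3}, we get for some $c>0$
\begin{equation}\label{balance}
\Gamma\frac\delta{\Theta^2}+\frac12{\mathcal Q}(\bar H,\bar\Psi)+\frac c{\Theta^2}\int\chi|S|^2U^{-N}\le o(1).
\end{equation}

By Proposition \ref{propform}, ${\mathcal Q}(\bar H,\bar\Psi)>0$ unless $\bar H$ and $\bar\Psi$ vanish. Suppose that $\delta/\Theta^2\to0$. Then \eqref{balance} gives $\bar H=0$, $\bar\Psi=0$ and $\int\chi|S|^2U^{-N}=o(\Theta^2)$. We also have $\bar T=0$, and $\int_{B_{4R}}(1-\chi)|S|^2U^{-N}=O(\delta)$ by \eqref{tail}. This contradicts the definition of $\Theta$.

So $\Theta\lesssim\sqrt\delta$, and \eqref{balance} gives $\Gamma\le0$ for every $\chi_0$. This means that $r^{n-2}\bar\beta$ is nonincreasing on $(0,1)$. By Claim \ref{claimw} we have $\beta\le C|x|^{-m}$, so $r^{n-2}\bar\beta\to0$ as $r\to0$. Hence $\bar\beta\le0$. Since $\beta\ge0$, the claim follows.
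\end{proof}

By Claims \ref{claimw} and \ref{claimbeta}, $|v/U-1|\lesssim(\jy/R)^m+o(1)$ on $B_R$. Together with \eqref{beta} and $\beta=0$, this shows that $v/U\to1$ uniformly on $B_R$. By the definition of $R$, we must have $R=\rho/\mu$. Then \eqref{Rmu} gives $\rho=O(\sqrt\mu)$, and Claim \ref{claimlocal} is proved.

\section{Blowing-up solutions above the critical dimensions}\label{secexamples}

We prove Theorems \ref{Th1}(ii) and \ref{Th2}(ii) together. We call them the scalar case and the vacuum case. We take $\tau=0$ and $\pi\,d\psi=0$, so that $W=0$. After multiplying $u$, $\sigma$ and $\pi$ by constants, the system reduces to
\begin{equation}\label{scalar}
Pu=n(n-2)u^{N-1}+au^{-N-1},
\end{equation}
where $P=\Delta_g+c_n(R_g-|d\psi|^2_g)$ and $a=c_n(|\sigma|_g^2+\pi^2)$.

Let $w_{ij}=1$ if $j\equiv i\pm1$ modulo $n$, $w_{ij}=-1$ if $j\equiv i\pm2$, and $w_{ij}=0$ otherwise. Let
$$E_{ij}(y)=\delta_{ij}\sum_kw_{ik}y_k^2-w_{ij}y_iy_j .$$
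The tensor $E$ is traceless and divergence-free, and $E(y)y=0$. It is invariant under sign changes and cyclic permutations of the coordinates.

\subsection*{The background} A metric can be made flat near two points while keeping its conformal Laplacian coercive \cite{Kob}. Let $\bar g$ be such a metric, and let ${\mathcal O}$ and ${\mathcal O}'$ be two disjoint flat balls. We identify ${\mathcal O}$ with a ball centered at $0$ in $\RR^n$. Let $\vartheta\not\equiv0$ be smooth with compact support in ${\mathcal O}'$, and let $\sigma_{ij}=E_{ij}(\partial)\vartheta$. This tensor is nonzero, traceless and divergence-free. Let $\pi=\vartheta$ in the scalar case and $\pi=0$ in the vacuum case.

The equation $(\Delta_{\bar g}+c_nR_{\bar g})u=au^{-N-1}$ has a positive solution. Indeed, small and large multiples of $(\Delta_{\bar g}+c_nR_{\bar g})^{-1}a$ are sub- and supersolutions. The linearization at this solution is coercive. We apply the implicit function theorem and rescale $u$. After multiplying $\sigma$ and $\pi$ by a small constant, we obtain a solution $\bar u>0$ of \eqref{scalar} for $(g,\psi)=(\bar g,0)$, with coercive linearization.

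\begin{claim}\label{claimcrit}
There is a polynomial $p$ of degree at most $2$ with the following property. Let $(H,\Psi)=(0,p(|y|^2)y_1)$ in the scalar case, and $(H,\Psi)=(p(|y|^2)E,0)$ in the vacuum case. Then $(1,0)$ is a nondegenerate critical point of
$$(t,z)\mapsto{\mathcal B}(t,z)+2(n-2)\omega\,\bar u(0)\,t^m .$$
\end{claim}

\begin{proof}
By Proposition \ref{propform}, the polynomials $p$ for which ${\mathcal Q}<0$ form a nonempty open cone. By symmetry, $(1,0)$ is a critical point of ${\mathcal B}(t,z)-m^{-1}{\mathcal Q}\,t^m$, and the Hessian there is diagonal. Its diagonal entries are quadratic forms in $p$. We check that none of them vanishes when $p(|y|^2)=|y|^2$.

For this $p$ we have ${\mathcal B}(t,0)=ct^{2j}$ with $c>0$, where $j=3$ in the scalar case and $j=4$ in the vacuum case. The entry in $t$ is $2j(2j-m)c\neq0$. In the scalar case ${\mathcal B}=c_n\int|\nabla\Psi|^2U_{t,z}^2$, so
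$$\partial_{z_i}^2{\mathcal B}(1,0)=c_n\int U^2\,\partial_i^2\big(|y|^4+8y_1^2|y|^2\big)>0 .$$
In the vacuum case, $\dv H=0$ and $H(y)y=0$ give $P_1U_{1,z}=O(|z|^2)$. Hence
$${\mathcal B}(1,z)=\frac{c_n}4\int|\nabla H|^2U_{1,z}^2-\frac12\int|H\nabla U_{1,z}|^2+O(|z|^4).$$
The entries in $z$ are equal by symmetry. With $I_6$ as in \eqref{defI}, their sum is
$$-\frac{c_n}4\int|\nabla H|^2\Delta_\xi(U^2)-(n-2)^2\int|H|^2\jy^{-2n}=2c_n(n+4)(n+9)I_6\int_{{\mathbb S}^{n-1}}|E|^2>0 .$$
So we can choose $p$ in the cone such that the Hessian is invertible. We then multiply $p$ by a constant so that $-m^{-1}{\mathcal Q}=2(n-2)\omega\,\bar u(0)$.
\end{proof}

\subsection*{The data} Let $\chi$ be a smooth radial function equal to $1$ on $B_1$ and supported in $B_2$. Let $\mu_k=2^{-k}$, $\eps_k=\mu_k^{m/2}$ and
$$(h_k,\psi_k)(x)=\eps_k\,\chi\Big(\frac{x-x_k}{r_k}\Big)\,(H,\Psi)\Big(\frac{x-x_k}{\mu_k}\Big).$$
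In the vacuum case, and in the scalar case with $n\ge23$, we take $x_k=(\frac1k,0,\dots,0)$ and $r_k=\frac1{10k^2}$. The supports are then disjoint. We use the fixed data given in ${\mathcal O}$ by
$$g=\exp\Big(\sum_{k\ge k_0}h_k\Big),\qquad\psi=\sum_{k\ge k_0}\psi_k ,$$
and by $(\bar g,0)$ elsewhere. The degree of $(H,\Psi)$ is less than $\frac m2$. So the series converge in $C^\infty$, and their sums tend to $0$ as $k_0\to+\infty$.

In the scalar case with $n=22$, we take $x_k=0$ and $r_k=r$ small and fixed, and we use the sequence of data $(g,\psi)=(\bar g,\psi_k)$. Since $\frac m2=5$, it converges in $C^\infty$, and the limit of $\psi_k$ is $O(r^3)$ in $C^2$.

In all cases $\sigma$ remains traceless and divergence-free, and $\pi\,d\psi=0$. For $k_0$ large, or $r$ small, the implicit function theorem gives solutions $\bar u_k$ of \eqref{scalar}, as close to $\bar u$ in $C^1$ as we wish. Their linearizations are uniformly coercive, and $\bar u_k(x_k)$ converges to a number $\bar u_\infty$ close to $\bar u(0)$.

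\subsection*{The reduction} We replace $u^{N-1}$ by $u_+^{N-1}$, and $u^{-N-1}$ by a smooth positive nonincreasing function which equals $u^{-N-1}$ for $u\ge\eta$ and is constant for $u\le0$. Weak solutions of the modified equation are classical and positive. As in Claim \ref{claimlower}, they have a positive lower bound independent of $\eta\le1$. So for $\eta$ small they solve \eqref{scalar}.

For $(t,z)$ in a compact neighborhood of $(1,0)$, let
$$V_k(x)=\chi\big(\mu_k^{-\frac14}(x-x_k)\big)\,\mu_k^{-m}U_{t,z}\Big(\frac{x-x_k}{\mu_k}\Big).$$
Note that $a=0$ on the support of $V_k$. We use the variable $y=(x-x_k)/\mu_k$, in which $\bar u_k$ becomes $\eps_k^2\bar u_k$. Since $N<3$,
\begin{equation}\label{inter}
\big|(\bar u_k+V_k)^{N-1}-\bar u_k^{N-1}-V_k^{N-1}\big|\lesssim\min\big(\bar u_kV_k^{N-2},\bar u_k^{N-2}V_k\big).
\end{equation}
The right-hand side is $O(\eps_k\mu_k)$ in $L^{2n/(n+2)}$. The error due to the cut-off is $O(\eps_k^{3/2})$ in the same norm. So $\bar u_k+V_k$ solves the equation up to an error $\eps_kP_1U_{t,z}+o(\eps_k)$.

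By the coercivity at $\bar u_k$ and the description of the kernel of $L$, the linearized operator is uniformly invertible in $H^1$ modulo the $n+1$ functions $\partial V_k$. The usual Lyapunov-Schmidt reduction, as in \cite{PreWei,RobVet}, then gives $\phi_k\in H^1(M)$, continuous in $(t,z)$ and of norm $O(\eps_k)$, with the following property. The function $u_k=\bar u_k+V_k+\phi_k$ solves the equation modulo a space of dimension $n+1$, and it solves it exactly if the numbers
$$\Gamma_{k,\partial}(t,z)=\int_M\big(Pu_k-n(n-2)(u_k)_+^{N-1}\big)\,\partial V_k$$
all vanish. In the variable $y$, $\phi_k/\eps_k$ converges weakly to some $\phi\in\dot H^1$. Since $P_1U_{t,z}$ is orthogonal to the kernel of $L_{t,z}$, the Lagrange multipliers disappear in the limit, and $\phi$ solves \eqref{corrector}.

We expand $\Gamma_{k,\partial}$, writing $V=U_{t,z}$. We have $\int\partial V\,P_1V=0$, and the cut-off contributes $O(\eps_k^3)$. By \eqref{inter} and dominated convergence, the terms without $\phi_k$ are
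$$\eps_k^2\int\partial V\,P_2V-n(n+2)\eps_k^2\,\bar u_\infty\int V^{N-2}\partial V+o(\eps_k^2).$$
The function $((\bar u_k+V_k)^{N-2}-V_k^{N-2})\partial V_k$ obeys the bound \eqref{inter}. So the term linear in $\phi_k$ is $\eps_k^2\int\phi P_1\partial V+o(\eps_k^2)$. The remaining integrand is $O(V^{N-2}\phi_k^2)$. Since $\dot H^1$ embeds compactly in $L^2(V^{N-2}dy)$, it contributes $\eps_k^2$ times the last term of \eqref{derB}, up to $o(\eps_k^2)$. Finally $\int nV^{N-1}=\omega t^m$. Therefore
$$\eps_k^{-2}\,\Gamma_{k,\partial}\to-\frac12\,\partial\Big({\mathcal B}(t,z)+2(n-2)\omega\,\bar u_\infty t^m\Big).$$
The argument applies along any convergent sequence of parameters, so the convergence is uniform. By Claim \ref{claimcrit} and degree theory, if $\bar u_\infty$ is close enough to $\bar u(0)$, the $\Gamma_{k,\partial}$ have a common zero near $(1,0)$ for all large $k$. The corresponding solutions satisfy $\int_{B_{x_k}(\mu_k)}u_k^N\gtrsim1$, so $\max u_k\to+\infty$. This proves Theorems \ref{Th1}(ii) and \ref{Th2}(ii).

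\section{A Harnack inequality}\label{secHarnack}

As in \cite{DruPre,Pre}, we need a Harnack inequality in the presence of the negative power. The version below uses the second equation, through \eqref{reg}, and it also controls $A_\alpha$. The setting is that of section \ref{secproof}. Only \eqref{lower}, \eqref{weakH}, \eqref{reg} and the first equation are used.

\begin{prop}\label{propHarnack}
For every $D>0$ there is $C>0$ such that the following holds for $\alpha$ large. If $s\le s_\alpha$ and $s^n\Phi_\alpha\le D$ on $B_x(2s)$, then
$$\sup_{B_x(s)}u_\alpha\le C\inf_{B_x(s)}u_\alpha,\qquad\sup_{B_x(s)}\frac{|A_\alpha|^2+\pi_\alpha^2}{u_\alpha^{N+2}}\le\frac C{s^2}.$$
\end{prop}

\begin{proof}
We rescale $B_x(2s)$ to $B_2$, and let $u$ and $A$ stand for $s^mu_\alpha$ and $s^nA_\alpha$. Let
$$\eta=\inf_{B_1}u,\qquad M(r)=\sup_{B_r}u,\qquad\lambda(r)=\Big(s^n+\sup_{B_r}|A|\Big)^{\frac2{N+2}}.$$
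We have $M(2)\le C$. By \eqref{lower}, $s^{2n}\le C\eta^{2N}\le C\eta^{N+2}$. Let $1\le r<r'\le2$ and $r''=\frac12(r+r')$. By \eqref{weakH} and \eqref{reg},
\begin{equation}\label{H1}
\lambda(r'')^{N+2}\le C(r'-r)^{-n}\eta\,M(r')^{N+1}+Cs^2M(r')^{N+2}+C\eta^{N+2}.
\end{equation}
In $B_{r''}$, the first equation gives $\Delta u\le Cu$ wherever $u\ge\lambda(r'')$. We apply the local maximum principle \cite[Theorem 4.1]{HanLin} to $(u-\lambda(r''))_+$, whose $L^1$-norm is at most $C\eta$ by \eqref{weakH}. This gives
$$M(r)\le C(r'-r)^{-n}\eta+C\lambda(r'').$$
Since $s\le s_\alpha\to0$, Young's inequality and \eqref{H1} yield
$$M(r)\le\tfrac12M(r')+C(r'-r)^{-n}\eta .$$
By \cite[Lemma 4.3]{HanLin}, $M(\frac32)\le C\eta$. Then \eqref{H1} gives $\lambda(1)\le C\eta$.
\end{proof}

\section{Local estimates for the conformal Killing operator}\label{secKorn}

We use two classical facts about a ball or an annulus in $\RR^n$, $n\ge3$, see \cite{Dain}. First, $\CK_\xi:H^1\to L^2$ has closed range. Second, the third derivatives of $W$ are linear combinations, with constant coefficients, of the second derivatives of $\CK_\xi W$. Let ${\mathcal P}_j$ be the space of polynomial vector fields of degree at most $j$, and let ${\mathcal T}_j$ be the corresponding space of symmetric tensors. For $j\ge2$, the second fact shows that $\CK_\xi W\in{\mathcal T}_{j-1}$ if and only if $W\in{\mathcal P}_j$. With the first fact, this gives
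\begin{equation}\label{Kornpoly}
{\rm dist}_{H^1}(W,{\mathcal P}_j)\le C_j\,{\rm dist}_{L^2}(\CK_\xi W,{\mathcal T}_{j-1}).
\end{equation}

For a general metric, Korn's inequality is not uniform on small balls, because the kernel of $\CK_g$ jumps in the flat limit. This is the reason given in \cite{Pre} for assuming conformal flatness. We get around it by working modulo polynomials.

\begin{prop}\label{propKorn}
Let $g$ range over a $C^\infty$-compact set of metrics on $\overline{B_1}$ with $g(0)=\xi$, and let $J\ge1$ be an integer. There are $k$ and $C$ such that the following holds for $s$ small, with $g_s=g(s\,\cdot)$. For any smooth vector field $W$ on $\overline{B_1}$ there are $P\in{\mathcal P}_k$ and $Q\in{\mathcal T}_k$ such that
$$\|W-P\|_{H^1}+\|Q\|\le C\big(\|\CK_{g_s}W\|_{L^2}+s^J\|W\|_{H^1}\big),\qquad\|\CK_{g_s}P-Q\|_{C^1}\le Cs^J\|W\|_{H^1}.$$
Moreover,
$$\|\CK_{g_s}W\|_{C^{0,1/2}(B_{1/2})}\le C\big(\|\CK_{g_s}W\|_{L^2}+\|\dv_{g_s}\CK_{g_s}W\|_{L^\infty}+s^J\|W\|_{H^1}\big).$$
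Norms with no domain indicated are taken on $B_1$.
\end{prop}

\begin{proof}
Let $\Pi_jW$ be the $H^1$-orthogonal projection of $W$ on ${\mathcal P}_j$, and let $\delta_j=\|W-\Pi_jW\|_{H^1}$. We write
$$\CK_\xi W=\CK_{g_s}W+(\CK_\xi-\CK_{g_s})(W-\Pi_jW)+(\CK_\xi-\CK_{g_s})\Pi_jW .$$
By Taylor's formula, the last term is within $C_js^J\|W\|_{H^1}$ of ${\mathcal T}_{j+J-1}$ in $C^1$. So \eqref{Kornpoly} gives
$$\delta_{j+J}\le C_j\big(\|\CK_{g_s}W\|_{L^2}+s\,\delta_j+s^J\|W\|_{H^1}\big).$$
We start from $\delta_2\le\|W\|_{H^1}$ and iterate $J$ times. This proves the estimate on $W-P$ for $P=\Pi_{J^2+2}W$. Taylor's formula gives $Q$, and the triangle inequality bounds it in $L^2$. All norms on ${\mathcal T}_k$ are equivalent, so $\CK_{g_s}P$ is controlled in $C^1$. The last estimate follows from interior regularity for the elliptic operator $\dv_{g_s}\CK_{g_s}$, applied to $W-P$.
\end{proof}

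\begin{prop}\label{proprigid}
Let $T$ be a polynomial of degree at most $\min(d,4)$ which satisfies $T(0)=0$ and \eqref{gauge}. Let $S$ be a traceless symmetric tensor on $\RR^n$ such that
$$\int|S|^2U^{-N}<\infty,\qquad\dv_\xi S=\kappa U^NdT .$$
Assume that, for some $k$, the restriction of $S$ to every ball belongs to $\CK_\xi(H^1)+{\mathcal T}_k$. Then $T=0$ and $S=0$.
\end{prop}

\begin{proof}
Let ${\mathcal T}'$ be a complement of $\CK_\xi{\mathcal P}_{k+1}$ in ${\mathcal T}_k$ spanned by homogeneous tensors. On each ball we have $S=\CK_\xi W+Q$, where $Q\in{\mathcal T}'$ is unique and $W$ is unique up to a conformal Killing field. So such a decomposition holds on $\RR^n$.

Let ${\mathcal A}_r=B_{2r}\setminus B_r$. By the closed range property and scaling, there are conformal Killing fields $X_r$ such that, in $L^2({\mathcal A}_r)$,
$$\|Q\|+r^{-1}\|W-X_r\|\le C\|S\|\le Cr^{-n}.$$
Hence $Q=0$. Cutting off $W-X_r$ in ${\mathcal A}_r$, we obtain fields $W_r$ supported in $B_{2r}$ such that $\CK_\xi W_r=S$ on $B_r$ and $\|\CK_\xi W_r\|_{L^2({\mathcal A}_r)}\le Cr^{-n}$.

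Let $Y$ be a polynomial field of degree at most $d+1$ with $\dv_\xi\CK_\xi Y=0$. Then $\int\langle\CK_\xi W_r,\CK_\xi Y\rangle=0$. Since $d<\frac n2$, we may let $r\to+\infty$ and get $\int\langle S,\CK_\xi Y\rangle=0$. Integrating by parts twice,
\begin{equation}\label{moments}
\int U^N\,Y\cdot\nabla T=0,\qquad\hbox{that is,}\qquad\int T\,\dv(U^NY)=0 .
\end{equation}
Taking $Y=y$ gives $T_{1,0}=0$. Next let $P$ be harmonic and homogeneous of degree $l$, with $1\le l\le d$, and take $Y=\nabla P$. Then $\dv(U^NY)=-2nlP\jy^{-2n-2}$. With \eqref{gauge}, this gives $T_{0,l}=0$ for $l\neq2$. For $l=2$ we can also take
$$Y=Py-\frac{n^2+2n-4}{2(n^2+4n-4)}\,|y|^2\nabla P .$$
This field satisfies $\dv_\xi\CK_\xi Y=0$ and, for some constant $c$,
$$\dv(U^NY)=\Big(c+\frac{n^3}{n^2+4n-4}|y|^2\Big)P\jy^{-2n-2}.$$
By \eqref{moments}, $T=T_{0,2}+|y|^2T_{1,2}$ is orthogonal in $L^2(\jy^{-2n-2}dy)$ to $P$ and $|y|^2P$ for all such $P$. So $T=0$. Then $\int\langle S,\CK_\xi W_r\rangle=0$, and letting $r\to+\infty$ gives $S=0$.
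\end{proof}

\section{The sign of the quadratic form}\label{secform}

By \eqref{P12} and \eqref{defB}, ${\mathcal Q}(H,\Psi)={\mathcal Q}(H,0)+{\mathcal Q}(0,\Psi)$.

\begin{prop}\label{propform}
Let $H$ and $\Psi$ have degree at most $d$, with $\Psi(0)=0$, $H$ traceless, $H=O(|y|^2)$ and $H(y)y=0$.

\emph{(i)} If $n\le29$ and $H\neq0$, then ${\mathcal Q}(H,0)>0$. If $n\le21$ and $\Psi\neq0$, then ${\mathcal Q}(0,\Psi)>0$.

\emph{(ii)} If $n\ge30$, there is a polynomial $p$ of degree at most $2$ such that ${\mathcal Q}(p(|y|^2)E,0)<0$, where $E$ is as in section \ref{secexamples}. If $n\ge22$, there is such a $p$ with ${\mathcal Q}(0,p(|y|^2)y_1)<0$.
\end{prop}

\begin{proof}
Let $\Upsilon=(\partial_i\partial_jH_{ij})U$. Since $H(y)y=0$, we have $P_1U=c_n\Upsilon$ and
\begin{equation}\label{Bexplicit}
\frac4{c_n}{\mathcal B}(1,0)=\int\big(|\nabla H|^2-2|\dv H|^2+4|\nabla\Psi|^2\big)U^2+4c_n\int\Upsilon\,L^{-1}\Upsilon .
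\end{equation}
We shall use the beta integrals
\begin{equation}\label{defI}
I_k=\int_0^\infty r^{k+n-3}(1+r^2)^{2-n}dr,\qquad\frac{I_{k+2}}{I_k}=\frac{n-2+k}{n-4-k}.
\end{equation}

{\it Step 1: separation of variables.} Write $2\Psi=\sum r^jK_j$ or $H=\sum r^jK_j$, where $r=|y|$. The $K_j$ are functions on ${\mathbb S}^{n-1}$ in the first case, and traceless symmetric tensors tangent to ${\mathbb S}^{n-1}$ in the second. We decompose them into spherical harmonics. The form \eqref{Bexplicit} is $O(n)$-invariant, so we may assume that all the $K_j$ belong to one irreducible module. The degrees $j$ then have the same parity. By scaling,
$$\frac4{c_n}{\mathcal B}(t,0)=\sum_{i,j}t^{i+j}b_{ij}\langle K_i,K_j\rangle_{L^2}$$
for some numbers $b_{ij}$. We have to study the matrix $\big((i+j)b_{ij}\big)$.

The first integral in \eqref{Bexplicit} contributes $(ij+e)I_{i+j}$ to $b_{ij}$, where $e$ is a constant. Let $\lambda=l(l+n-2)$. For scalar harmonics of degree $l$ we have $e=\lambda$. For tensors,
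$$e\,\|K\|^2=\|\nabla K\|^2+2\|K\|^2-2\|\dv K\|^2,$$
with derivatives taken on the sphere. There are three kinds of tensor harmonics.

(a) If $K$ is divergence-free, then $e>0$. The quadratic part of $H$ has the form $C_{ikjl}y_ky_l$, with $C$ an algebraic Weyl tensor. It is harmonic and of this kind, with $e=2n$.

(b) If $K$ is the Lie derivative of the round metric along a divergence-free field, then $e=0$.

(c) If $K$ is the traceless Hessian of a scalar harmonic of degree $l\ge2$, let $\varsigma=\frac{n-2}{n-1}(\lambda-n+1)$. Then $e=\lambda-2n+4-2\varsigma$ and $\|\dv\dv K\|^2=\varsigma\lambda\|K\|^2$. Since $r^{j-2}\dv\dv K_j$ is a polynomial, only the degrees $j\ge l+2$ occur.

The term $\Upsilon$ vanishes except in case (c).

\smallskip{\it Step 2: the modes with $\Upsilon=0$.} Here $b_{ij}=(ij+e)I_{i+j}$ with $e\ge0$, so the diagonal entries are positive. Consider two degrees $i$ and $j=i+2$, and let $k=i+j$. We have $(i^2+e)(j^2+e)\ge(ij+e)^2$. So the corresponding $2\times2$ minor is positive as soon as
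$$\frac{k^2-4}{k^2}\cdot\frac{I_{k-2}I_{k+2}}{I_k^2}=\frac{k^2-4}{k^2}\cdot\frac{(n-2)^2-k^2}{(n-4)^2-k^2}>1 .$$
This is equivalent to $k^2>n-2$, which holds for $k\ge6$ and $n\le29$. The pair of degrees $(1,3)$ only occurs for $\Psi$, with $l=1$ and $n\ge14$. Its minor has the sign of $-(n^2-30n+80)$, which is positive for $14\le n\le21$. Since $d\le4$ when $n\le21$, this proves (i) for $\Psi$.

If $n\ge22$, the degrees $1,3,5$ are allowed for $\Psi$, with $e=n-1$. By \eqref{defI}, the determinant of the matrix $\big((i+j)b_{ij}/2I_2\big)$ is
$$-\frac{288\,n^3(n-2)(n-3)(n+2)^2(n+4)}{(n-6)^4(n-8)^3(n-10)^2(n-12)}\,\big(3n^3-88n^2+692n-1632\big).$$
It is negative for all $n\ge22$. This proves (ii) for $\Psi$.

If $n\le29$, then $d\le6$. So the only $3\times3$ block for $H$ has degrees $2,4,6$ and $e=2n$, and it occurs when $n\ge26$. The determinant of the matrix $\big((i+j)b_{ij}/4I_4\big)$ is
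$$-\frac{768\,(n-2)(n-3)(n+2)^3(n+4)^2(n+6)}{(n-8)^4(n-10)^3(n-12)^2(n-14)}\,\big(n^3-42n^2+416n-1152\big).$$
The cubic factor is increasing for $n\ge26$. It equals $-21$ at $n=29$ and $528$ at $n=30$. Hence this block is positive definite for $26\le n\le29$, and it has a negative eigenvalue for $n\ge30$. This proves (ii) for $H$.

\smallskip{\it Step 3: the modes of kind} (c), {\it for $n\le29$.} Let $\varrho=1+r^2$, and let $P$ be harmonic and homogeneous of degree $l$. A computation gives
$$L\big(\varrho^{k-1}PU\big)=4\varrho^{-2}\,{\mathcal D}(\varrho^k)\,PU,$$
$${\mathcal D}(\varrho^k)=\tfrac12(k+l-1)(n-2k)\varrho^k-k(n+1-k)\varrho^{k-1}.$$
The operator ${\mathcal D}$ is triangular and invertible on polynomials in $\varrho$ of degree at most $3$. Let $p_{l+2}=\varrho^2$ and $p_{l+4}=\varrho^3-\varrho^2$. Then
$$b_{ij}=(ij+e)I_{i+j}+c_n\varsigma\lambda\int_0^\infty p_i\,({\mathcal D}^{-1}p_j)\,r^{2l+n-1}\varrho^{-n-1}dr .$$
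The moments $M_k=\int_0^\infty r^{2l+n-1}\varrho^{k-n-1}dr$ satisfy
$$\frac{M_{k+1}}{M_k}=\frac{2(n-k)}{n-2l-2k},\qquad I_{2l+4}=M_4-M_3 .$$
Substituting, we find
$$b_{l+2,l+2}=\Big((l+2)^2-\frac\lambda{n-1}\Big)^2\frac{M_4}{2(l+1)(n-4)}>0 .$$
The only block of size $2$ has $l=2$ and degrees $4,6$, and it occurs for $26\le n\le29$. For this block the same formulas give
$$\frac{b_{44}b_{66}}{b_{46}^2}=\frac{(n-12)(n^2-n-32)}{(n+4)(n-6)(n-14)}.$$
In these four dimensions the ratio exceeds $1.16$. The block is positive definite as soon as the ratio exceeds $\frac{10^2}{8\cdot12}=\frac{25}{24}$. This proves (i) for $H$.
\end{proof}

\end{document}
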